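# Dimension theory for diamonds: a problem of Fargues and Scholze

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the dualizing complex of a connected cohomologically smooth diamond $X$ over a geometric point sits in degree $-2\dim X$. This answers a question of Fargues and Scholze. We also prove that canonical compactifications of finite-dimensional spatial diamonds are spatial, and we replace Scholze's bound $3\operatorname{dim.trg}f$ for the cohomological dimension of $f_!$ by the sharp bound $2\operatorname{dim.trg}f$.

## 1. Introduction

Fix primes $\ell\ne p$. The letters $C,L$ denote complete algebraically closed nonarchimedean fields of characteristic $p$, and $\operatorname{Spa}C=\operatorname{Spa}(C,O_C)$. A map $f\colon X\to S$ of small v-stacks is *fdcs* if it is compactifiable (hence separated), representable in locally spatial diamonds, and locally of finite $\operatorname{dim.trg}$. Its *geometric fibres* are the diamonds $X_C=X\times_S\operatorname{Spa}C$. We write $\dim$ for Krull dimension. All functors are derived.

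Fargues and Scholze ask for a good dimension theory of locally spatial diamonds [FS, Problem I.11.1]. In particular, they ask whether the dimension of a connected cohomologically smooth spatial diamond over $\operatorname{Spa}C$ is half the degree in which its dualizing complex sits.

### Previous results

For smooth rigid varieties the answer is yes, by Huber's Poincaré duality [Hub]. For general diamonds, Scholze proved $\dim\le\operatorname{dim.trg}$ and $R^if_!=0$ for $i>3\operatorname{dim.trg}f$ [Sch, §21, Theorem 22.5]. The factor $3$ appears because the canonical compactification was not known to be spatial. Gulotta, Hansen and Weinstein introduced prespatial diamonds to get around this, and obtained the same bound [GHW, Proposition 3.7]. Mann [Man] relies on their construction.

Birkbeck et al. proved a fibre dimension formula for partially proper diamonds [B+, §3.2]. Gleason and Lourenço work with a dimension $\dim_\ell$, defined as half the universal cohomological dimension of $f_!$ [GL, §2.1]. Temkin proved monotonicity of the field invariant underlying $\operatorname{dim.trg}$ [T2].

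To my knowledge, there was no general lower bound for the degree of the dualizing complex in terms of dimension, and this degree was not known to be even.

### New results

**Theorem A.** Let $f\colon X\to S$ be fdcs and $\ell$-cohomologically smooth, with $X\neq\emptyset$ and $f^!\mathbb F_\ell$ concentrated in degree $-m$. Then $m=2\operatorname{dim.trg}f$, and every nonempty open subset of a geometric fibre has Krull dimension $m/2$.

For $S=\operatorname{Spa}C$ and $X$ connected, this answers the question for both notions of dimension. Representability matters: the stack $*/\mathbb Z_\ell$ is $\ell$-cohomologically smooth with dualizing complex in odd degree [Man, Theorem 10.13].

**Theorem B.** Let $f\colon X\to S$ be fdcs, with $X\ne\emptyset$ and $d=\operatorname{dim.trg}f<\infty$.

1. $R^if_!F=0$ for all étale $\mathbb F_\ell$-sheaves $F$ and all $i>2d$.
2. Some geometric fibre $X_L$ has $\dim X_L=d$ and carries an $\mathbb F_\ell$-sheaf $M$ with $H^{2d}_c(X_L,M)\ne0$.

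Thus $\operatorname{dim.trg}f$ is the largest Krull dimension of a geometric fibre, and it equals $\dim_\ell f$ for every $\ell\neq p$.

**Theorem C.** Let $f\colon X\to S$ be separated and representable in spatial diamonds. Suppose each geometric fibre has finite Krull dimension, as happens when $\operatorname{dim.trg}f<\infty$. Then the canonical compactification $\overline X\to S$ is representable in spatial diamonds.

I do not treat compactifications of infinite-dimensional diamonds. Theorem 9 extends Theorem A to universally locally acyclic complexes. Corollary 10 shows that dimension is v-local on the target and additive along smooth covers.

### Method

Mann observed that cohomological smoothness is decided by the unit sheaf and the single base change of $f$ along itself [Man, §§7–8]. This observation builds on the 2-category of Lu–Zheng [LZ] and was found independently by Zavyalov.

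We show that a similar base change detects dimension. If a point $\operatorname{Spa}L\to X$ has topological transcendence degree $n$ over $C$, then $\operatorname{Spa}L\times_{\operatorname{Spa}C}\operatorname{Spa}L$ contains, near the diagonal, a pro-$p$ cover of an $n$-dimensional polydisc. This produces cohomology in degree $2n$ over $L$, and relative dualizability carries the information back to $C$. The matching upper bound comes from Theorem C.

## 2. Quoted results

**(Q1) Compactification** [Sch, §§18, 22]. For separated $f\colon X\to S$, the canonical compactification is given on totally disconnected spaces by
$$\overline X(R,R^+)=X(R,R^\circ)\times_{S(R,R^\circ)}S(R,R^+).$$
It commutes with base change, is a diamond if $X$ and $S$ are, and is proper over $S$ if $f$ is quasicompact. The map $j\colon X\to\overline X$ is injective, and it is open if $f$ is compactifiable. For quasicompact fdcs maps, $f_!=\overline f_*j_!$. Over a spatial base, a general $f_!$ is the filtered colimit of these functors over the quasicompact opens of $X$.

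**(Q2) Points** [Sch, Proposition 21.9, §13]. A rank one point $x$ of a quasiseparated diamond defines a subdiamond $\operatorname{Spa}C_x/G_x$, with $G_x$ a profinite group acting continuously and faithfully on $C_x$. The rank one points of a qcqs diamond form a compact Hausdorff space, its Berkovich quotient. The map sending $y$ to its rank one generization $y^\circ$ is continuous.

**(Q3) Transcendence degree.** For a rank one point $x$ of a diamond over $\operatorname{Spa}C$, define:

- $a(x)$, the transcendence degree of the residue field extension of $C_x/C$;
- $d(x)$, the least transcendence degree over $C$ of a dense subfield of $C_x$.

Abhyankar's inequality gives $a(x)\le d(x)$. When finite, the second invariant cannot increase on passing to a complete algebraically closed subextension [T2, Theorem 2.3.2]. So for fdcs maps, Scholze's $\operatorname{dim.trg}f$ is the supremum of $d(x)$ over the rank one points of the geometric fibres. It is subadditive under composition, does not increase under base change, and is zero for quasi-pro-étale maps [Sch, §21].

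**(Q4) Bounds for $\mathbb F_\ell$-sheaves** [Sch, Propositions 21.11 and 21.16, Theorem 22.5 and its proof].

- (a) If $Y$ is spatial over $\operatorname{Spa}C$, then $H^i(Y,F)=0$ for $i>\dim Y+\operatorname{dim.trg}(Y/C)$.
- (b) If $g$ is proper and representable in spatial diamonds, then $R^ig_*F=0$ for $i>2\operatorname{dim.trg}g$. See also the proof of [GHW, Proposition 3.7].

**(Q5) Relative duality** [Man, Proposition 7.7, Lemma 8.2, Remark 8.3]. Put $D_f(A)=\mathcal Hom(A,f^!\mathbb F_\ell)$. The complex $A$ is *$f$-dualizable* if and only if the natural map
$$\mathrm{pr}_1^*D_f(A)\otimes \mathrm{pr}_2^*A\to\mathcal Hom(\mathrm{pr}_1^*A,\mathrm{pr}_2^!A)$$
on $X\times_SX$ is an isomorphism. In that case $D_f(A)$ commutes with every base change. The map $f$ is $\ell$-cohomologically smooth if and only if $\mathbb F_\ell$ is $f$-dualizable and $f^!\mathbb F_\ell$ is invertible.

The $f$-dualizable complexes are exactly the universally locally acyclic ones. They are overconvergent, meaning that the stalks at $x$ and $x^\circ$ agree [FS, Theorem IV.2.23, Proposition IV.2.4].

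## 3. The canonical compactification is spatial

### Set-up

Let $X_0$ be a spatial diamond, separated over $S=\operatorname{Spa}(C,C^+)$. Put
$$Y=\overline{X_0},\qquad X=X_0\times_S\operatorname{Spa}C .$$
Then $Y$ is a qcqs diamond and $X$ is spatial. The map $X\to Y$ is a quasicompact injection whose image contains all rank one points.

Choose a quasi-pro-étale surjection $q\colon\widetilde Y\to Y$ with $\widetilde Y$ strictly totally disconnected. Let $s_1,s_2\colon R=\widetilde Y\times_Y\widetilde Y\to\widetilde Y$ be the projections. They are spectral and generalizing.

For $T\subset|Y|$ write $\widetilde T=q^{-1}(T)$. The subsets of this form are the *invariant* ones: those with the same preimage under $s_1$ and $s_2$. Call $T$ pro-constructible if $\widetilde T$ is. Points are pro-constructible, and so is the generalizing subset $X$.

If $T$ is pro-constructible, the closure of $\widetilde T$ is its set of specializations. This set is invariant because $s_1,s_2$ are generalizing. So it is the preimage of the closure $\operatorname{cl}(T)$ of $T$ in $|Y|$. Consequently:

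- $\operatorname{cl}(T)$ is the set of specializations of points of $T$;
- $|X|$ has the subspace topology;
- the generizations of $y\in|Y|$ are the images of the generizations of any lift of $y$, so they form a chain.

For closed $Z\subset|Y|$, call $V\subset Z$ *c-open* if $\widetilde V$ is quasicompact and open in $\widetilde Z$. Then $Y$ is spatial if and only if its c-open subsets form a basis.

Let $\pi\colon|Y|\to B$ be the Berkovich quotient. A subscript $N\subset B$ or $b\in B$ denotes the part of a space lying over $N$ or $b$. We will often use the following fact.

> **Spreading.** If a quasicompact space mapping continuously to $B$ has no point over $b$, then it has no point over some closed neighbourhood of $b$.

**Lemma 1.** Let $k_b$ be the residue field of $C_b$, and put $\kappa_b=k_b^{G_b}$. Then $|Y_b|$ is the Riemann–Zariski space of valuation rings of $\kappa_b$ containing $C^+/\mathfrak m_C$.

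*Proof.* Let $C_b^+$ be the integral closure of $C^++\mathfrak m_{C_b}$ in $C_b$. By (Q1), the map $\operatorname{Spa}C_b/G_b\to X$ extends to a qcqs map
$$\operatorname{Spa}(C_b,C_b^+)/G_b\to Y_b$$
that is bijective on $(L,L^+)$-points for all valuation rings $L^+$. It is therefore an isomorphism [Sch, Lemma 12.5].

The space $|\operatorname{Spa}(C_b,C_b^+)|$ consists of the valuation rings of $k_b$ containing $C^+/\mathfrak m_C$. The group $G_b$ acts on $k_b$ with open stabilizers, so $k_b/\kappa_b$ is Galois and $G_b$ surjects onto its Galois group. Restriction of valuations to $\kappa_b$ is surjective, spectral and generalizing, hence a quotient map. Its fibres are the $G_b$-orbits. ∎

### Local equations

A diamond may have few functions, but approximately invariant functions on $\widetilde Y$ are enough.

For closed $N\subset B$, call $h\in O(\widetilde Y)$ an *invariant unit over $N$* if
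$$|s_1^*h-s_2^*h|<|s_2^*h|$$
at all rank one points of $R_N$. Then $|s_1^*h|=|s_2^*h|\neq0$ at every point of $R_N$. The displayed condition is open in the Berkovich quotient of $R$. By spreading, an invariant unit over $\{b\}$ is one over a closed neighbourhood of $b$.

A *gauge over $N$* is an expression $P=\min_i\max_j|h_{ij}|$ in finitely many invariant units over $N$. It takes a value in the value group of each point of $\widetilde Y_N$. For gauges $P,Q$ and $n\geq1$, the condition $P^n\le Q$ defines an invariant quasicompact open subset of $\widetilde Y_N$, and hence a c-open subset of $Y_N$.

**Lemma 2.** Let $b\in B$.

1. Every quasicompact open subset of $Y_b$ equals $\{P\le1\}_b$ for a gauge $P$ over a closed neighbourhood of $b$.
2. If $U\subset X$ is quasicompact open, then $U_N=X_N\cap\{P\le1\}$ for some closed neighbourhood $N$ of $b$ and some gauge $P$ over $N$.

*Proof.* (1) By Lemma 1, such a subset is a finite union of finite intersections of sets $\{v:u\in O_v\}$ with $u\in\kappa_b^\times$. Constant gauges give the empty set and the whole space. So it suffices to find $h\in O(\widetilde Y)$ whose residue class, at every rank one geometric point of $\widetilde Y_b$, is the image of $u$. Such an $h$ is an invariant unit over $\{b\}$, and $|h|\le1$ defines $\{v:u\in O_v\}$.

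The set $\widetilde Y_b$ is an intersection of clopen subsets of $\widetilde Y$. It is therefore strictly totally disconnected, and $O(\widetilde Y)$ has dense image in $O(\widetilde Y_b)$. Lift $u$ to $O_{C_b}^\times$ and pull it back to the $G_b$-torsor
$$\widetilde Y_b\times_{Y_b}\operatorname{Spa}(C_b,C_b^+)\to\widetilde Y_b .$$
This torsor is a limit of finite étale covers. Approximate the function, to distance $<1$, by a function on one of these covers. That cover has a section. Pull back along the section, and approximate again by some $h\in O(\widetilde Y)$. Since $u$ is $G_b$-invariant, $h$ has the required residue classes.

(2) By (1), choose $P$ with $U_b=X_b\cap\{P\le1\}$. The locus in $\widetilde X_N$ where the two conditions disagree is pro-constructible and has no point over $b$. Apply spreading. ∎

### Induction on boundaries

Call a closed subset $T\subset X$ *admissible* if every $b\in B$ has a closed neighbourhood $N$ and a gauge $Q$ over $N$ with the following property. For every $x\in T_N$ and every generization $x'$ of $x$,
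$$x'\in T\iff Q(x')>1. \tag{1}$$
The set $X$ is admissible, with $Q=|\varpi^{-1}|$ for a pseudouniformizer $\varpi\in C$.

**Lemma 3.** Let $T\neq\emptyset$ be admissible and finite-dimensional, and let $U\subset X$ be quasicompact open. Let $T_1$ be the set of points of $T\setminus U$ having a generization in $T\cap U$. Put $Z'=\operatorname{cl}(T\setminus U)$ and $E=\operatorname{cl}(T_1)$.

1. $T_1$ is admissible and $\dim T_1<\dim T$.
2. $E=\operatorname{cl}(T\cap U)\cap Z'$.
3. Let $P$ define $U$ over $N$ as in Lemma 2, and let $Q$ satisfy (1) over $N$. Then the sets $Z'_N\cap\{P^n\le Q\}$ decrease with $n$, and their intersection is $E_N$.

*Proof.* (1) The set $T_1=(X\cap\operatorname{cl}(T\cap U))\setminus U$ is closed in $X$. Every chain in $T_1$ extends by a point of $T\cap U$, so the dimension drops. Generizations form chains and $U$ is open, so a generization of a point of $T_1$ lies in $T_1$ exactly when it lies outside $U$. Thus the local gauges of $U$ satisfy (1) for $T_1$.

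(2) The inclusion $\subset$ is clear. Let $z\in Z'$, and choose a generization $x\in T\setminus U$ of $z$. If $z$ also has a generization $u\in T\cap U$, then $u$ and $x$ are comparable. As $U$ is open, $u$ generizes $x$, so $x\in T_1$. This proves (2), and also shows that
$$z\in E\iff x\in T_1 .$$

(3) We have $P>1$ on $Z'_N$, so the sets decrease. Take $z\in Z'_N$ and $x$ as above. Let $\Gamma$ be the value group of a lift of $x$; in it, $P(x)>1$ and $Q(x)>1$.

The generizations $x_H$ of the lift correspond to the proper convex subgroups $H\subset\Gamma$. The point $x_H$ lies over $U$ exactly when $P(x)\in H$. It lies over $T$ exactly when $Q(x)\notin H$. Hence $x\in T_1$ if and only if $Q(x)$ lies outside the convex subgroup generated by $P(x)$. Equivalently,
$$P(x)^n\le Q(x)\quad\text{for all }n\ge1 .$$

If these inequalities hold at $z$, they hold at its generization $x$. Conversely, if they all hold at $x$, they are all strict there, because $P(x)>1$. Strict inequalities pass to the specialization $z$. ∎

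**Proposition 4.** Let $T$ be admissible and finite-dimensional, and put $Z=\operatorname{cl}(T)$. For every $b\in B$ and every open neighbourhood $O$ of $b$, there is a c-open $W\subset Z$ with $Z_b\subset W\subset Z_O$.

*Proof.* Induct on $\dim T$. The case $T=\emptyset$ is trivial. Since $X$ is spatial, we can choose a quasicompact open $U$ with $X_b\subset U\subset X_O$. Use the notation of Lemma 3. Note that $\pi(E)\subset\pi(U)\subset O$.

Fix $b'\in\pi(E)$. Choose a closed neighbourhood $N\subset O$ of $b'$ carrying gauges $P,Q$ as in Lemma 3. The induction hypothesis for $T_1$ gives a c-open $V_0\subset E$ that contains $E_{b'}$ and lies over the interior of $N$.

Choose a quasicompact open $\mathcal V\subset\widetilde Z'$, lying over the interior of $N$, with $\mathcal V\cap\widetilde E=\widetilde V_0$. It need not be invariant. However, the symmetric difference
$$\Delta=s_1^{-1}\mathcal V\ \triangle\ s_2^{-1}\mathcal V$$
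is pro-constructible in $R$ and disjoint from $s_1^{-1}\widetilde E$.

Put $\mathcal G_n=\widetilde Z'_N\cap\{P^n\le Q\}$. These invariant sets decrease to $\widetilde E_N$. By compactness of the constructible topology, $\Delta$ is disjoint from $s_1^{-1}\mathcal G_n$ for some $n$. Then $\mathcal V\cap\mathcal G_n$ is invariant. It is quasicompact and open in $\widetilde Z'$, since $\mathcal V\subset\widetilde Z'_N$. So it descends to a c-open subset of $Z'$ that contains $E_{b'}$ and lies over $O$.

Finitely many of these subsets cover $E$. Their union is a c-open $V'\subset Z'$ with $E\subset V'\subset Z'_O$. Set
$$W=\operatorname{cl}(T\cap U)\cup V'.$$
By Lemma 3(2), $Z\setminus W=Z'\setminus V'$, which is closed. The set $\widetilde W$ is a union of two quasicompact sets. Thus $W$ is c-open in $Z$. It lies over $O$, and it contains $Z_b$ because $Z'_b=\emptyset$. ∎

### Proof of Theorem C

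First keep the setting above, and assume $\dim X<\infty$. Let $\Omega\subset|Y|$ be open, $y\in\Omega$, and $b=\pi(y)$. By Lemma 2(1) and spreading, there is a gauge $P$ over a closed neighbourhood $N$ of $b$ with
$$y\in\{P\le1\}\subset\Omega .$$
Apply Proposition 4 to $T=X$, whose closure is $Y$. It gives a c-open $W\subset Y$ that contains $Y_b$ and lies over the interior of $N$. Then $W\cap\{P\le1\}$ is a c-open neighbourhood of $y$ inside $\Omega$. So $Y$ is spatial.

For a general base, [Sch, Proposition 13.4] reduces us to strictly totally disconnected $S$. Let $Y$ be the compactification, and choose $\widetilde Y$ and $R$ as before. The components of $S$ have the form $\operatorname{Spa}(C,C^+)$, so each fibre $Y_\sigma$, for $\sigma\in\pi_0(S)$, is spatial.

Given $y\in Y_\sigma$ and an open neighbourhood $\Omega$ in $Y$, choose a c-open $V_0\subset Y_\sigma$ with $y\in V_0\subset\Omega$. Extend $\widetilde V_0$ to a quasicompact open $\mathcal V\subset\widetilde\Omega$. The set $s_1^{-1}\mathcal V\,\triangle\, s_2^{-1}\mathcal V$ has compact image in $\pi_0(S)$, and this image misses $\sigma$. So $\mathcal V$ is invariant over a clopen neighbourhood of $\sigma$, where it descends to a c-open neighbourhood of $y$ inside $\Omega$. ∎

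## 4. Upper bounds

**Proof of Theorem B(1).** By base change and (Q1), we may assume that $S$ is spatial and $f$ is quasicompact. By Theorem C, the proper map $\overline f$ is representable in spatial diamonds. Its geometric fibres have the same rank one points and fields as those of $f$, so $\operatorname{dim.trg}\overline f=d$. Apply (Q4)(b) to $j_!F$. ∎

Over a field we need a finer bound.

**Lemma 5.** If $X$ is spatial and fdcs over $\operatorname{Spa}C$, then $\dim X=\sup_xa(x)$.

*Proof.* Put $Y=\overline X$, and let $k$ be the residue field of $C$. Every chain of specializations lies in a single fibre $X_b$. This is a nonempty open subset of $Y_b$, the Riemann–Zariski space of $\kappa_b/k$. Abhyankar's inequality gives $\dim Y_b\le a(b)$.

Conversely, $X_b$ contains all valuation rings containing some finitely generated $k$-algebra $R_0\subset\kappa_b$. Enlarge $R_0$ so that it has dimension $a(b)$. By Krull's theorem, a chain of primes of this length in $R_0$ is dominated by a chain of primes in a valuation ring of $\kappa_b$ containing $R_0$. The corresponding localizations form a chain of length $a(b)$ in $X_b$. ∎

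**Lemma 6.** Let $X$ be spatial and fdcs over $\operatorname{Spa}C$, and let $F$ be an étale $\mathbb F_\ell$-sheaf. Suppose $a(x^\circ)\le a$ and $d(x^\circ)\le d$ whenever $F_x\ne0$. Then $H^i_c(X,F)=0$ for $i>a+d$.

*Proof.* By Theorem C, $Y=\overline X$ is spatial, so its cohomology commutes with filtered colimits. It therefore suffices to treat a subsheaf $G\subset j_!F$ generated by finitely many sections over quasicompact separated étale $Y$-spaces.

The set of points where $G$ has nonzero stalk is the union of the images of the supports of these sections. It is quasicompact, so its image $N\subset B$ is closed. The closed generalizing subset $Y_N$ is a spatial subdiamond [Sch, Proposition 11.20]. As $G$ vanishes on its complement, $R\Gamma(Y,G)=R\Gamma(Y_N,G)$.

We have $\dim Y_N\le a$ by Lemma 1, and $\operatorname{dim.trg}(Y_N/C)\le d$. Apply (Q4)(a). ∎

## 5. A polydisc near the diagonal

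Let $X$ be fdcs over $\operatorname{Spa}C$, and let $x$ be a rank one point. Put $L=C_x$ and $n=d(x)$.

Choose $t_1,\dots,t_n\in L$ such that the algebraic closure of $C(t_1,\dots,t_n)$ is dense in $L$. Let $r_i$ be the distance from $t_i$ to the algebraic closure of $C(t_j:j\ne i)$. Minimality of $n$ gives $r_i>0$.

Choose $\rho\in|L^\times|$ smaller than all $r_i$. Let $\mathbb D=\operatorname{Spa}(\mathcal O,\mathcal O^\circ)$ be the perfectoid closed polydisc
$$\{|\tau_i-t_i|\le\rho\text{ for all }i\}$$
over $L$, with coordinates $\tau_i$ and Gauss norm $\|\cdot\|$. We regard $L\subset\mathcal O$ as the constants.

**Lemma 7.** There are a complete perfect field $K$ with $C(t)\subset K\subset L$ and an isometric $C$-algebra map $\sigma\colon K\to\mathcal O$ such that $\sigma(t_i)=\tau_i$ and the absolute Galois group of $K$ is pro-$p$.

*Proof.* Consider pairs of an intermediate field $K$ and a $C$-algebra map $\sigma\colon K\to\mathcal O$ with $\sigma(t_i)=\tau_i$ and
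$$\|\sigma(u)-u\|<|u|\qquad\text{for all }u\in K^\times. \tag{2}$$
Such a map is isometric.

There is such a pair with $K=C(t)$. This is a version of Temkin's perturbation argument [T1, Theorem 3.1.9]. Let $0\ne F\in C[\tau_1,\dots,\tau_n]$. Substitute $t_j$ for $\tau_j$ for all $j\ne i$. Every root of the resulting polynomial has distance at least $r_i$ from $t_i$. So the divided derivatives satisfy
$$|\partial_i^{(m)}F(t)|\le r_i^{-m}|F(t)|.$$
Apply this in each variable in turn. Taylor's formula then gives $\|F(\tau)-F(t)\|<|F(t)|$. Hence $F(\tau)$ is a unit, and (2) holds on $C(t)$.

By Zorn's lemma, choose a maximal pair. Condition (2) extends to the completion and to the perfection of $K$, so $K$ is complete and perfect. We rule out two possibilities.

*The residue field of $K$ has a nontrivial finite separable extension.* Lift the minimal polynomial of a generator to a monic $h\in O_K[z]$, and choose a root $\theta\in L$. By (2) and Hensel's lemma in $\mathcal O^\circ$, the polynomial $\sigma(h)$ has a root $\theta'$ with $\|\theta'-\theta\|<1=|\theta|$.

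*There are a prime $e\ne p$ and $u\in K^\times$ with $|u|\notin|K^\times|^e$.* Choose $\theta\in L$ with $\theta^e=u$, and put $\theta'=\theta\,(\sigma(u)/u)^{1/e}$ using the binomial series. Again $\|\theta'-\theta\|<|\theta|$.

In either case the power basis of $K(\theta)/K$ is orthogonal:
$$\Big|\sum u_i\theta^i\Big|=\max_i|u_i\theta^i|.$$
So $\theta\mapsto\theta'$ extends $\sigma$ while preserving (2), contradicting maximality.

Thus $K$ has no nontrivial tamely ramified extension. Its absolute Galois group equals its wild inertia group, which is pro-$p$. ∎

**Proposition 8.** There is an étale $\mathbb F_\ell$-sheaf $M$ on $X_L$ such that, for every $A\in D_{\text{ét}}(X,\mathbb F_\ell)$, the complex $A_x[-2n]$ is a direct summand of $R\Gamma_c(X_L,A_L\otimes M)$.

*Proof.* Take $(K,\sigma)$ from Lemma 7. The field $L$ is a completed algebraic closure of $K$. Hence
$$h\colon\widetilde{\mathbb D}=\operatorname{Spa}L\times_{\operatorname{Spa}K,\sigma}\mathbb D\longrightarrow\mathbb D$$
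is a torsor under a pro-$p$ group. It is proper, and $h_!\mathbb F_\ell=h_*\mathbb F_\ell$ is the colimit of the direct images from its finite levels. The normalized traces are compatible and split $\mathbb F_\ell\to h_*\mathbb F_\ell$.

We have $R\Gamma_c(\mathbb D,\mathbb F_\ell)\cong\mathbb F_\ell[-2n]$ by Poincaré duality [Hub]. So $\mathbb F_\ell[-2n]$ is a summand of $R\Gamma_c(\widetilde{\mathbb D},\mathbb F_\ell)$.

The first projection and the structure map of $\mathbb D$ define
$$g\colon\widetilde{\mathbb D}\longrightarrow\operatorname{Spa}L\times_{\operatorname{Spa}C}\operatorname{Spa}L\xrightarrow{\ x\times\mathrm{id}\ }X_L .$$
The first arrow is injective, because $\tau_i$ is the pullback of $t_i$ from the first factor. It is also quasicompact, hence quasi-pro-étale [Sch, §10]. The second arrow is quasi-pro-étale by (Q2). Thus $\operatorname{dim.trg}g=0$.

Both $\widetilde{\mathbb D}$ and $X_L$ are fdcs over $\operatorname{Spa}L$, so $g$ is fdcs ([Sch, Proposition 22.3], [Man, Lemma 5.5]). By Theorem B(1), $M=g_!\mathbb F_\ell$ is a sheaf in degree zero.

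Finally, $g^*A_L$ is constant with value $A_x$. The projection formula gives
$$R\Gamma_c(X_L,A_L\otimes M)=A_x\otimes R\Gamma_c(\widetilde{\mathbb D},\mathbb F_\ell).\qquad∎$$

**Proof of Theorem B(2).** Choose a rank one point $x$ of a geometric fibre with $d(x)=d$. Proposition 8 with $A=\mathbb F_\ell$ gives $H^{2d}_c(X_L,M)\ne0$. Then $H_c^{2d}(U,M)\neq0$ for some quasicompact open $U\subset X_L$. Lemmas 5 and 6 give $2d\le\dim U+d$. Since $\dim X_L\le d$, equality holds. ∎

## 6. The degree of the dualizing complex

**Theorem 9.** Let $f\colon X\to\operatorname{Spa}C$ be fdcs with $X$ spatial. Let $A\neq0$ be a bounded $f$-dualizable complex, and put
$$m=\max\{\,j+2d(x): x\text{ of rank one},\ H^j(A)_x\ne0\,\}.$$
Then the lowest nonzero cohomology sheaf of $D_f(A)$ is in degree $-m$. Moreover, the maximum is attained at a pair $(j,x)$ with $a(x)=d(x)$.

*Proof.* By (Q5), $A$ is overconvergent. For each $j$ with $H^j(A)\ne0$, let $a_j$ and $d_j$ be the maxima of $a(x)$ and $d(x)$ over the rank one points with $H^j(A)_x\neq0$. Set
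$$m'=\max_j(j+a_j+d_j)\ \le\ \max_j(j+2d_j)=m .$$

*Upper bound.* Let $U\to X$ be separated and étale, with $U$ spatial. The invariants $a(x)$ and $d(x)$ are unchanged under étale maps. Lemma 6 and the hypercohomology spectral sequence give $R\Gamma_c(U,A)\in D^{\le m'}$. Since
$$R\Gamma(U,D_f(A))=R\Gamma_c(U,A)^\vee$$
and such $U$ form a basis, $D_f(A)\in D^{\ge-m'}$.

*Lower bound.* Suppose $D_f(A)\in D^{\ge-r}$. Take $(j,x)$ with $H^j(A)_x\ne0$, and take $L$ and $M$ from Proposition 8. By (Q5),
$$D_{f_L}(A_L)=D_f(A)_L\in D^{\ge-r}.$$
Since $M$ is a sheaf,
$$R\Gamma_c(X_L,A_L\otimes M)^\vee=R\operatorname{Hom}(M,D_{f_L}(A_L))\in D^{\ge-r}.$$
By Proposition 8, the left side has nonzero cohomology in degree $-j-2d(x)$. Hence $m\le r$.

Together these bounds give $m'=m$ and the first assertion. Choose $j$ with $j+a_j+d_j=m$. Since $j+2d_j\le m$, we have $a_j=d_j$. A point $x$ with $H^j(A)_x\ne0$ and $a(x)=a_j$ then satisfies $a(x)=d(x)=d_j$. ∎

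**Proof of Theorem A.** Smoothness and the dualizing complex are compatible with base change and with restriction to open subsets. Let $U$ be a nonempty quasicompact open subset of a geometric fibre $X_C$.

Apply Theorem 9 to $\mathbb F_\ell$ on $U$. It gives $m=2\operatorname{dim.trg}(U/C)$, and a point $x\in U$ with $a(x)=m/2$. By Lemma 5, $\dim U=m/2$. Taking suprema over such $U$ proves the theorem. ∎

**Corollary 10.** Let $f\colon X\to S$ be fdcs, with $X\neq\emptyset$ and $d=\operatorname{dim.trg}f<\infty$.

1. The base change of $f$ along any surjection $S'\to S$ of small v-stacks has $\operatorname{dim.trg}$ equal to $d$.
2. Let $g\colon X'\to X$ be surjective, fdcs and $\ell$-cohomologically smooth, with $g^!\mathbb F_\ell$ in degree $-2e$. Then $\operatorname{dim.trg}(fg)=d+e$.

*Proof.* Both upper bounds follow from (Q3) and Theorem A. For the lower bounds, take $L$ and $M$ as in Theorem B(2).

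(1) For some extension $L'/L$, the map $\operatorname{Spa}L'\to S$ lifts to $S'$. By base change, $H_c^{2d}(X_{L'},M_{L'})\ne0$. Apply Theorem B(1).

(2) By duality, $f_L^!\mathbb F_\ell\notin D^{>-2d}$. Since $g$ is smooth and surjective,
$$(fg)_L^!\mathbb F_\ell=g_L^*f_L^!\mathbb F_\ell\otimes g_L^!\mathbb F_\ell\notin D^{>-2d-2e}.$$
On the other hand, apply Theorem B(1) to étale opens of $X'_L$ and dualize, as in the proof of Theorem 9. This shows that the same complex lies in $D^{\ge-2\operatorname{dim.trg}(fg)}$. ∎
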